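\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Loss}{Loss}

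\title[The Erd\H{o}s similarity problem in dimension three]{On the Erd\H{o}s similarity problem in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A set is measure-universal if each set of positive Lebesgue measure contains an affine copy of it. Finite sets have this property, and Erd\H{o}s conjectured that no other subset of the line does. We show that the corresponding statement is false on $\R^d$ for every $d\ge3$, even when only similar copies are allowed. We construct an infinite compact set in $\R^3$ that can be moved into any set of positive measure by a rotation, a dilation and a translation. The proof orders the frequencies of a set, including those of higher order, by their degree in a transcendental number. The problem on the line and in the plane remains open.
\end{abstract}

\maketitle

\section{Introduction}

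Which patterns is a set forced to contain merely because it has positive measure? Steinhaus \cite{St} observed that every finite pattern appears, once we are allowed to shrink it. This paper is about whether an infinite pattern can be unavoidable in the same way. We follow the terminology of Gallagher, Lai and Weber \cite{GLW}, with one addition.

\begin{definition}
Let $A\subset\R^d$.
\begin{enumerate}
\item A set $x+T(A)$, with $x\in\R^d$ and $T$ linear and invertible, is an {\bf affine copy} of $A$. It is a {\bf similar copy} if $T$ is a positive multiple of an orthogonal map.
\item $A$ is {\bf measure-universal} if each measurable subset of $\R^d$ of positive measure contains an affine copy of $A$.
\item $A$ is {\bf similarity-universal} if each such set contains a similar copy of $A$.
\end{enumerate}
\end{definition}

The last two notions agree on the line, where Erd\H{o}s \cite{Er} posed his problem in 1974. In general, (3) implies (2).

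\medskip

{\bf Conjecture (Erd\H{o}s):} Every measure-universal set is finite.

\medskip

Much is known in support of the conjecture on $\R^1$; see the surveys \cite{Sv,JLM}. Falconer \cite{Fa} and Eigen \cite{Ei} proved non-universality for sequences decreasing to zero with $a_{n+1}/a_n\to1$, and Bourgain \cite{Bo} proved it for sums of three infinite sets. Kolountzakis \cite{Ko} showed that any infinite set can be avoided at almost every scale. Geometric sequences were settled recently by OpenAI \cite{OAI} (see also \cite{IY}), and Jiang and Xi \cite{JX} extended that argument to $\liminf a_{n+1}/a_n>0$. Gallagher, Lai and Weber \cite{GLW} considered the problem on $\R^d$. They proved that Cantor sets with thick projections are not measure-universal, and listed the case of countably infinite sets as unknown. Shmerkin and Yavicoli \cite{SY} later reached much thinner Cantor sets on $\R^d$.

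The closest result in the opposite direction is due to Feng, Lai and Xiong \cite{FLX}: a lacunary sequence has a \emph{bi-Lipschitz} image in every set of positive measure. A bi-Lipschitz map can place each point separately, whereas a similarity has only finitely many parameters. To our knowledge, no infinite similarity-universal set was known in any dimension.

\subsection{Main Results.} We show that such sets exist in three-dimensional space.

\begin{theorem}\label{thm:main}
There are distinct points $a_n\to0$ in $\R^3$ such that the compact set $A=\{0,a_1,a_2,\dots\}$ is similarity-universal. More precisely, for every measurable $E\subset\R^3$ of positive measure there are $x\in\R^3$, $\lambda>0$ and $O\in SO(3)$ with
$$
x+\lambda O(A)\subset E .
$$
\end{theorem}

The same set works in all higher dimensions, and its copies are abundant.

\begin{theorem}\label{thm:high}
Let $d\ge3$ and regard $A$ as a subset of $\R^3\times\{0\}\subset\R^d$. If $E\subset\R^d$ is measurable, then for almost every $x\in E$ there are arbitrarily small $\lambda>0$ such that $x+\lambda O(A)\subset E$ for some $O\in SO(d)$.

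In particular, the statement of the Erd\H{o}s conjecture fails on $\R^d$ for every $d\ge3$, both for affine and for similar copies.
\end{theorem}

Let us describe the idea. The difficulty comes from sets $E$ that oscillate very rapidly. To a first approximation, the conditions $x+Ta_n\in E$ then interact only through relations $\sum\xi_n\otimes a_n=0$ between frequencies $\xi_n$ of $E$. We take $a_n$ to be $\tau^{3^n}$ times a rational vector, with $\tau$ transcendental, and we reveal the frequencies in the order of their \emph{degree in $\tau$}. A given frequency then affects different points $a_n$ at different times. At each time we reweight a measure on the similarities so as to push the affected points into $E$. If only one point is affected, this costs nothing. It also leaves the joint law of any two other points unchanged, because any three of the $a_n$ are linearly independent. Knowing these joint laws, we can bound the cost of all remaining times independently of the number of points.

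Linear frequencies are not enough to carry this out, and we rely on Szegedy's higher order Fourier decomposition \cite{Sz1}. We also use Bergelson's PET induction \cite{Be}. Higher order structure was applied to Euclidean configurations by Ziegler \cite{Zi}, who found approximate copies of finite patterns in sets of positive upper density. The successive reweighting is in the spirit of the distortion method for covering systems \cite{BBMST}.

\subsection{Some discussion and open problems.} The table records whether an infinite universal set exists.

\medskip
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
 & Affine copies & Similar copies\\
\hline
$\R^1$ and $\R^2$ & Unknown & Unknown\\
\hline
$\R^d$, $d\ge3$ & Yes - Theorem \ref{thm:high} & Yes - Theorems \ref{thm:main}, \ref{thm:high}\\
\hline
\end{tabular}
\end{center}
\medskip

We do not settle the original problem on the line. Our theorem puts some projection of $A$ into each linear set of positive measure, but the projection depends on the set. The proof needs three dimensions because it rotates the pattern while two of its points stay fixed. Still, the result shows that a finite number of parameters is not an obstruction to universality, and it leads us to propose the following.

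\begin{conjecture}
Infinite similarity-universal sets also exist on $\R^1$ and $\R^2$.
\end{conjecture}

In Section \ref{sec:construction} we construct $A$ and deduce both theorems from a semicontinuity statement, Proposition \ref{prop:semi}. Section \ref{sec:prelim} recalls higher order Fourier analysis, and Section \ref{sec:averages} applies it to averages over similarities. Section \ref{sec:estimates} contains two elementary estimates, and Section \ref{sec:semi} proves the proposition. Throughout, $e(t)=e^{2\pi it}$, $|E|$ is the measure of $E$, and $X\lesssim Y$ means $X\le CY$ with an \emph{absolute} constant $C$.

\section{Construction of a universal set on $\R^3$}\label{sec:construction}

Identify $\R^3$ with the imaginary quaternions. For a quaternion $q\neq 0$, the map $T_qa=qa\bar q$ is $|q|^2$ times a rotation. Let $Q=\{1\le|q|\le2\}$ and $\Omega=\T^3\times Q$, with normalized Lebesgue measure. We regard $\omega=(x,q)\in\Omega$ as the map
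$$
\omega(a)=x+T_qa\in\T^3 .
$$
Let $\ell\subset\R^3$ be a line with unit direction $\mathbf n$. The rotation about $\ell$ by $\theta\in\R/4\pi\Z$ has the form $R_\theta a=T_za+c$, where $z=\cos\frac\theta2+\mathbf n\sin\frac\theta2$. The formula $\omega\circ R_\theta=(x+T_qc,\,qz)$ defines a measure-preserving circle action on $\Omega$. Let $P_\ell$ be the operator of averaging over this action. It is a conditional expectation, and $\omega(a)$ is invariant for each $a\in\ell$.

A finite set $U\subset\Q^3$ is in {\bf general position} if any three or fewer of its elements are linearly independent, and each line through $0$ that misses $U$ lies in at most two of the planes spanned by pairs from $U$. The subscript $e$ will range over the subsets of $U$ of size one or two, written $u$ and $uu'$. Fix a transcendental number $\tau>0$.

\begin{definition}[Frame]
A {\bf frame} $\cC$ consists of a set $U$ in general position, points $a_1,\dots,a_N$ and a finite family $\cL$ of lines, with the following properties.
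\begin{enumerate}
\item[(F1)] $a_n$ is a positive rational multiple of $\tau^{3^n}u_n$, where $u_1,\dots,u_N\in U$ are distinct, and $|a_{n+1}|\le|a_n|/2$.
\item[(F2)] Each $\ell\in\cL$ comes with a constant $c_\ell\in[1,64]$ and a pair $e_\ell\subset U$ such that $\ell\subset\Span e_\ell$, and $a_n\in\ell$ whenever $u_n\in e_\ell$.
\item[(F3)] $\cL$ contains the line through $a_m$ and $a_n$ for all $m<n$.
\end{enumerate}
\end{definition}

For $f\ge0$ on $\T^3$ and $\ell\in\cL$, define a function on $\Omega$ by
$$
W_\ell(f)=c_\ell\prod_{a_n\in\ell}\big(2f(\omega(a_n))\big)^4 .
$$
Let $X_f$ be the set of $x\in\T^3$ such that $f$ has average at least $3/4$ on every half-open dyadic cube containing $x$.

\begin{definition}[System and loss]
Let $f:\T^3\to[0,1]$ be Borel. Consider bounded Borel functions $\Phi\ge0$ and $0\le Z_e\le1$ on $\Omega$, and put
$$
J=4\sum_e(1-Z_e)^2,\qquad Z_\ell=Z_uZ_{u'}Z_{uu'}\quad\text{if }e_\ell=uu' .
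$$
They form a {\bf system} for $f$ if, almost everywhere,
\begin{enumerate}
\item[(S1)] $J\le1$ on $\{\Phi>0\}$;
\item[(S2)] $\int\Phi(x,q)\,dq\le1$;
\item[(S3)] $P_\ell(\Phi Z_\ell)\le W_\ell(f)$ for all $\ell\in\cL$.
\end{enumerate}
The {\bf loss} of $f$ is the following infimum over all systems:
$$
\Loss_\cC(f)=\inf\int_{X_f}\Big(1-\int\Phi\,(1-J)\,dq\Big)dx .
$$
\end{definition}

One should think of $\Phi$ as a density on the similarities, and of the weights $Z_e$ as a record of small errors in its marginals. The outer integrand in the loss lies in $[0,1]$. By (S1), $Z_e\ge1/2$ on $\{\Phi>0\}$, so
\begin{equation}\label{eq:eight}
P_\ell\Phi\le8P_\ell(\Phi Z_\ell).
\end{equation}

For $f_i,f:\T^3\to[0,1]$, we say that $f_i\to f$ {\bf with defect $D$} if $f_i\to f$ weakly in $L^2$ and $\|f_i-f\|_2^2\to D$. In that case
\begin{equation}\label{eq:weak}
\|1-f_i\|_2^2\to\|1-f\|_2^2+D\qquad\text{and}\qquad|X_{f_i}\setminus X_f|\to0 .
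\end{equation}
The second limit holds because a point outside $X_f$ is outside $X_{f_i}$ for all large $i$.

The next proposition is the heart of the paper. What matters is that $C_0$ does not depend on the frame.

\begin{proposition}\label{prop:semi}
There is an absolute constant $C_0$ with the following property. Let the frames $\cC_i$ be obtained from a frame $\cC$ by adding lines $\ell_i^1,\dots,\ell_i^p$, whose number, constants and pairs do not depend on $i$. Suppose that each $\ell_i^t$ converges to a line $\ell^t$ of $\cC$ that contains the same points $a_n$, and that $c_{\ell_i^t}\ge8c_{\ell^t}$. If $f_i\to f$ with defect $D$, then
$$
\liminf_{i\to\infty}\Loss_{\cC_i}(f_i)\le\Loss_\cC(f)+C_0D .
$$
\end{proposition}

\noindent{\bf Proof of Theorem \ref{thm:main}.} Put $C_1=C_0+2^{10}$ and fix $\epsilon_0>0$ with $(C_1+4)\epsilon_0<1/2$. Call a frame $\cC$ \emph{good} if there is $\delta<1/2$ such that
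\begin{equation}\label{eq:good}
\Loss_\cC(f)\le C_1\|1-f\|_2^2+\delta\qquad\text{for all }f .
\end{equation}
Let $w=(1,0,0)$ and $u_0=(0,1,0)$.

\medskip

{\bf Claim:} We can choose $u_n$ and $a_n$, with $|a_1|<\epsilon_0/100$, so that for every $N$ the set $U=\{w,u_0,\dots,u_N\}$, the points $a_1,\dots,a_N$ and the following lines form a good frame:
\begin{itemize}
\item $\R w$, with pair $wu_0$ and constant $1$;
\item $\R u_n$ for $1\le n\le N$, with pair $wu_n$ and constant $8$;
\item the line through $a_m$ and $a_n$ for $m<n\le N$, with pair $u_mu_n$ and constant $64$.
\end{itemize}

\medskip

For $N=0$, take $\Phi=Z_e=1$. For the induction we use the following remark. Suppose that $\cC$ is good and that frames $\cC_i$ satisfy, along every subsequence,
\begin{equation}\label{eq:transfer}
\liminf\Loss_{\cC_i}(f_i)\le\Loss_\cC(f)+C_1D\quad\text{whenever $f_i\to f$ with defect $D$.}
\end{equation}
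Then $\cC_i$ is good for large $i$. Otherwise, fix $\delta'\in(\delta,1/2)$ and take infinitely many $f_i$ with $\Loss_{\cC_i}(f_i)>C_1\|1-f_i\|_2^2+\delta'$. A subsequence converges with some defect, and \eqref{eq:weak}, \eqref{eq:good} and \eqref{eq:transfer} give $\delta'\le\delta$.

Suppose the $N$-th frame has been constructed. We first add a direction. Consider the finitely many planes spanned by an element of $U$ together with either another element of $U$, or a line in which two planes spanned by pairs from $U$ meet. Any rational vector outside these planes can be added to $U$ without destroying general position. Add one such vector $w'$. The frame remains good, since the new weights can be taken equal to $1$.

Now add the line $\R(w+w'/i)$, with pair $ww'$ and constant $8$. These lines converge to $\R w$, so the new frame is good for large $i$ by Proposition \ref{prop:semi}. For large $i$ the vector $u=w+w'/i$ also avoids the planes above. Fix such an $i$ and replace $w'$ by $u$ in $U$. This only renames the weights, so we obtain a good frame $\cC$ containing the line $\R u$. Put $u_{N+1}=u$.

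Next we add a point. Let $a^i=\tau^{3^{N+1}}u/i$. Form $\cC_i$ by adding to $\cC$, for each $m\le N$, the line through $a_m$ and $a^i$, with pair $u_mu$ and constant $64$. These lines converge to $\R u_m$, so Proposition \ref{prop:semi} applies. For large $i$, let $\cC_i^+$ be the frame $\cC_i$ with the additional point $a_{N+1}=a^i$.

A system for $f_i$ on $\cC_i$ becomes a system on $\cC_i^+$ if we multiply $\Phi$ by the indicator of $\{f_i(\omega(a^i))\ge1/2\}$. Both $x$ and $\omega(a^i)$ are invariant under rotation about $\R u$, and $P_{\R u}\Phi\le64$ by \eqref{eq:eight}. Hence
$$
\Loss_{\cC_i^+}(f_i)\le\Loss_{\cC_i}(f_i)+64\,\big|\{\omega:\ x\in X_{f_i},\ f_i(\omega(a^i))<1/2\}\big| .
$$
Let $f_i\to f$ with defect $D$. Since $f\ge3/4$ almost everywhere on $X_f$, \eqref{eq:weak} bounds the last measure by
$$
16\int_\Omega|f_i(\omega(a^i))-f(x)|^2\,d\omega+o(1)=16D+o(1).
$$
So the frames $\cC_i^+$ satisfy \eqref{eq:transfer}, and are good for large $i$. This proves the claim.

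\medskip

Let $A=\{0,a_1,a_2,\dots\}$, and let $E\subset\R^3$ have positive measure. After rescaling around a density point and passing to a subset, we may assume that $E$ is a compact subset of $[\epsilon_0/20,1-\epsilon_0/20]^3$ with $|E|>1-\epsilon_0$. Let $f=\one_E$ on $\T^3$. The dyadic maximal inequality gives
$$
|X_f|\ge1-4\epsilon_0>C_1\epsilon_0+1/2 .
$$
By \eqref{eq:good}, each of our frames has a system for $f$ in which $\Phi$ is not almost everywhere zero. By (S3) for the lines $\R u_n$, almost every $\omega$ with $\Phi(\omega)>0$ sends $a_1,\dots,a_N$ into $E$. By compactness, some $\omega=(x,q)$ sends all of $A$ into $E$ modulo $\Z^3$. Choose the representative $x\in E$. As $|T_qa|<\epsilon_0/20$ for $a\in A$, we conclude that $x+T_q(A)\subset E$ in $\R^3$. \qquad$\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{thm:high}.} By Fubini's theorem, a set of positive measure in $\R^d$ has a slice of positive measure parallel to $\R^3\times\{0\}$. It therefore contains a set $x+\lambda O(A)$. We may assume that $E$ is compact. For $\lambda_0>0$, the set $Y$ of those $x$ for which $x+\lambda O(A)\subset E$ with some $\lambda<\lambda_0$ and some $O$ is $\sigma$-compact. If $E\setminus Y$ had positive measure, a piece of it with small diameter would contain such a copy. Since $0\in A$, that piece would meet $Y$, which is absurd. Now let $\lambda_0\to0$ along a sequence. \qquad$\Box$

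\section{Preliminaries on higher order Fourier analysis}\label{sec:prelim}

Fix a non-principal ultrafilter on $\mathbb N$. We write ${}^*Y$ for the ultrapower of $Y$, $\cO$ for the ring of finite hyperreals and $\st$ for the standard part. The spaces $\bA={}^*\T^3$ and ${}^*\Omega$ carry their Loeb measures. We use the basic facts about these measures freely \cite{Cu}. Fubini's theorem holds, and $\st$ preserves measure. A set of positive measure contains an internal set of positive measure. Each bounded measurable function is, almost everywhere, the ultralimit of Borel functions with the same bounds.

Put $\Delta_th(x)=h(x+t)\overline{h(x)}$. The Gowers seminorms on $L^\infty(\bA)$ are given by $\|h\|_{U^1}=|\int h|$ and $\|h\|_{U^{k+1}}^{2^{k+1}}=\int\|\Delta_th\|_{U^k}^{2^k}dt$. The only deep result that we quote is the following; see in particular Section 3.5 of \cite{Sz1}.

\begin{theorem}[Szegedy]\label{thm:sz}
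There are translation-invariant $\sigma$-algebras $\cF_0\subset\cF_1\subset\cdots$ on $\bA$ such that, for bounded $h$,
$$
\|h\|_{U^{k+1}}=0\iff\E(h|\cF_k)=0 .
$$
Here $\cF_0$ is trivial, and $\cF_1$ is generated by the functions $\st e(\xi\cdot x)$, $\xi\in{}^*\Z^3$. For $k\geq 1$, call an $\cF_k$-measurable function $\chi$ a {\bf character of order $k$} if $|\chi|=1$ and $\Delta_t\chi$ is $\cF_{k-1}$-measurable for every $t$. Then any two of the spaces $\chi L^2(\cF_{k-1})$ are equal or orthogonal, and together they span $L^2(\cF_k)$.
\end{theorem}

These spaces are translation-invariant. Under multiplication of characters they form an abelian group $\widehat\bA_k$, which we write additively. Let $\chi_\gamma$ generate $\gamma\in\widehat\bA_k$. A function $h\in L^\infty(\cF_k)$ has the bounded components $h_\gamma=\chi_\gamma\E(h\overline{\chi_\gamma}|\cF_{k-1})$, and a countable {\bf spectrum}
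$$
\spec h=\{\gamma:h_\gamma\ne0\}=\{\gamma:\|h\overline{\chi_\gamma}\|_{U^k}>0\}.
$$
Translation preserves the spectrum, and $\spec(hh')\subset\spec h+\spec h'$. If $|h|\le1$, then $\|h\overline{\chi_\gamma}\|_{U^k}^{2^k}=\|h_\gamma\overline{\chi_\gamma}\|_{U^k}^{2^k}\le\|h_\gamma\|_2$, and so
\begin{equation}\label{eq:bessel}
\sum_\gamma\|h\overline{\chi_\gamma}\|_{U^k}^{2^{k+1}}\le1 .
\end{equation}

The next lemma is also due to Szegedy \cite{Sz2}. We include a proof in the form that we need.

\begin{lemma}\label{lem:symbol}
Let $\chi$ be a character of order $k\ge2$. There are a countable subgroup $\Gamma\subset\widehat\bA_{k-1}$ and a map $\sigma:\bA\to\widehat\bA_{k-1}$, additive modulo $\Gamma$, such that $\spec\Delta_t\chi\subset\sigma(t)+\Gamma$ for all $t$. The image of $\sigma$ is countable if and only if $\chi$ is $\cF_{k-1}$-measurable.
\end{lemma}

\begin{proof}
For $h\in L^\infty(\cF_{k-1})$ put $\mathcal D(h)=\spec h-\spec h$. The $\gamma$-component of $\Delta_th$ is $\sum_\beta h_{\beta+\gamma}(x+t)\overline{h_\beta(x)}$, and the terms are orthogonal as functions of $(x,t)$. Thus $\spec\Delta_th\subset\mathcal D(h)$ for all $t$, and each $\gamma\in\mathcal D(h)$ lies in $\spec\Delta_th$ for a set of $t$ of positive measure.

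Let $\Gamma_0$ be the set of $\gamma$ that lie in $\spec\Delta_t\Delta_{t'}\chi$ for a set of $(t,t')$ of positive measure. Integrating \eqref{eq:bessel} shows that $\Gamma_0$ is countable. Fix any $t$ and let $\gamma\in\mathcal D(\Delta_t\chi)$. For a set of $t'$ of positive measure,
$$
\gamma\in\spec\Delta_{t'}\Delta_t\chi=\spec\Delta_t\Delta_{t'}\chi\subset\mathcal D(\Delta_{t'}\chi).
$$
Applying the first paragraph to each such $\Delta_{t'}\chi$, we get $\gamma\in\Gamma_0$. So the non-empty set $\spec\Delta_t\chi$ lies in one coset of the group $\Gamma$ generated by $\Gamma_0$. Choose $\sigma(t)$ in it. Additivity follows from $\Delta_{t+t'}\chi(x)=\Delta_t\chi(x+t')\Delta_{t'}\chi(x)$.

If $\chi$ is $\cF_{k-1}$-measurable, then $\sigma$ takes values in the countable set $\mathcal D(\chi)+\Gamma$. Conversely, if $\sigma$ has countable image, some $\gamma$ lies in $\spec\Delta_t\chi$ for a set of $t$ of positive measure. By the Gowers--Cauchy--Schwarz inequality,
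$$
0<\int\|\chi(\cdot+t)\overline{\chi\chi_\gamma}\|_{U^{k-1}}^{2^{k-1}}\,dt\le\|\chi\|_{U^k}^{2^{k-1}} .
$$
So $\chi$ is not orthogonal to $L^2(\cF_{k-1})$, and it belongs to that space by Theorem \ref{thm:sz}.
\end{proof}

This lets us multiply frequencies of any order by real numbers. For $k\ge2$, let $M_k$ be the group of maps $\sigma:\cO^3\to\widehat\bA_{k-1}$ that are additive modulo some countable subgroup, divided by the subgroup of maps with countable image. The rule $(c\sigma)(t)=\sigma(ct)$ makes $M_k$ an $\cO$-module, and in particular a real vector space. Lemma \ref{lem:symbol} gives an injective homomorphism $\widehat\bA_k\to M_k$. We call the image of a character its {\bf symbol}. For $k=1$, let $M_1={}^*\R^3/\cO^3$, and let the symbol of $e(\xi\cdot x)$ be the class of $\xi$.

Let $\cB_0\subset\cF_1$ be the $\sigma$-algebra generated by $\st$, and let $\cB_k=\cF_k$ for $k\ge1$. For $\sigma\in M_k$, put $V_\sigma=\chi L^\infty(\cB_{k-1})$ if $\chi$ has symbol $\sigma$, and $V_\sigma=\{0\}$ if there is no such $\chi$. For each $k\ge1$, the spaces $V_\sigma$ are mutually orthogonal, they span $L^2(\cB_k)$, and
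$$
V_0=L^\infty(\cB_{k-1}),\qquad V_\sigma V_{\sigma'}\subset V_{\sigma+\sigma'},\qquad\overline{V_\sigma}=V_{-\sigma},
$$
where the bar is complex conjugation.

\section{Averages over similarities}\label{sec:averages}

The next lemma says that only finitely many orders matter, and that a correlation forces a linear relation between symbols.

\begin{lemma}\label{lem:average}
Let $b_0,\dots,b_n\in\cO^3$, $h_0,\dots,h_n\in L^\infty(\bA)$, $\psi\in L^\infty(\Omega)$ and
$$
I=\int_{{}^*\Omega}\psi(\st\omega)\prod_ih_i(\omega(b_i))\,d\omega .
$$
\begin{enumerate}
\item[(a)] There is $s=s(n)\ge1$ such that $I=0$ whenever $\E(h_0|\cB_s)=0$ and $\st b_0$ differs from $0,\st b_1,\dots,\st b_n$.
\item[(b)] If $h_i\in V_{\sigma_i}$ with $\sigma_i\in M_k$, and $I\ne0$, then $\sum_i\langle b_i,v\rangle\sigma_i=0$ for all $v\in\cO^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
By density in $L^1$, we may take $\psi=e(m\cdot x)\one_B(q)$, with $m\in\Z^3$ and $B\subset Q$ a ball. We treat $e(m\cdot x)$ as one more function $h_i\in V_0$, with $b_i=0$.

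\medskip

(a) Consider more generally maps $\pi_i(q)=T_qb_i+L_iq$, where $L_i$ is linear and all coefficients are finite. Assume that for each $i\ne0$:
\begin{itemize}
\item either $b_i=b_0$ or $\st b_i\ne\st b_0$;
\item the derivative of $\st(\pi_0-\pi_i)$ has rank three at some point.
\end{itemize}
This holds in our case, because $q\mapsto T_qb$ has rank three at every $q\ne0$ when $b\ne0$. Group the indices into classes according to the value of $b_i$, and list the class of $0$ first. We show that
\begin{equation}\label{eq:pet}
\int_{{}^*B}\int_\bA\prod_ih_i(x+\pi_i(q))\,dx\,dq=0
\end{equation}
if $\|h_0\|_{U^s}=0$, for some $s$ depending only on the sizes of the classes. If $0$ is the only index, $s=1$ works.

Otherwise choose $j\ne0$ in the last class. Translating $x$, we may assume $\pi_j=0$. We apply van der Corput's inequality: average over shifts of $q$ in a small standard ball, and use Cauchy--Schwarz in $x$ to remove $h_j$. It then suffices to show that, for almost every $t\in\cO^4$,
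$$
\int_{{}^*B}\int_\bA\prod_{i\ne j}h_i(x+\pi_i(q+t))\,\overline{h_i(x+\pi_i(q))}\,dx\,dq=0 .
$$
This has the form \eqref{eq:pet}, once constant terms are absorbed into the functions. In the last class $\pi_i$ is linear, and the two factors merge into $(\Delta_{L_it}h_i)(x+L_iq)$. So the last class loses one member, the others double, and no class is created. The procedure therefore ends after a bounded number of steps. It remains to check that the hypotheses persist.

If the last class is that of $0$, then $\st L_0$ has rank three. Hence $\|\Delta_{L_0t}h_0\|_{U^{s-1}}=0$ for almost every $t$, while the remaining differences $\pi_0-\pi_i$ are unchanged. Otherwise $\st b_0\ne0$, and we take $\overline{h_0(x+\pi_0(q))}$ as the distinguished factor. The standard part of $\pi_0(q)-\pi_0(q+t)$ has rank three if $\st t\ne0$. For $i\ne0$, the rank condition for $\pi_0(q)-\pi_i(q+t)$ holds at $t=0$, and hence whenever $\st t$ is outside a proper algebraic set. This proves (a).

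\medskip

(b) We first note that
\begin{equation}\label{eq:ac}
\text{the law of }T_{q_1}+\dots+T_{q_9}\text{ in the space of $3\times3$ matrices is absolutely continuous,}
\end{equation}
when the $q_i$ are independent and uniform in $B$. Indeed, the range of the derivative of this sum contains each $T_{q_i}$. Since rotations span all matrices, these nine are linearly independent almost everywhere.

Let $k=1$. Factors from $L^\infty(\cB_0)$ can be absorbed into $\psi$ before our reduction, so we may take $h_i=e(\xi_i\cdot x)$. Then $I$ is zero or a multiple of the Fourier transform of the law of $T_q$ at the matrix $\Xi=\sum\xi_ib_i^{\mathsf T}$. By \eqref{eq:ac} and the Riemann--Lebesgue lemma, $I\ne0$ forces $\Xi$ to be finite. So $\Xi v=\sum\langle b_i,v\rangle\xi_i$ is finite, as required.

Let $k\ge2$, and write $h_i=\chi_ig_i$ with $g_i\in L^\infty(\cF_{k-1})$. With $t_i=T_qb_i$,
$$
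\prod_ih_i(x+t_i)=\prod_i\chi_i(x)\cdot\prod_i\Delta_{t_i}\chi_i(x)\,g_i(x+t_i).
$$
The integral in $x$ is non-zero for all $q$ in some internal set $B'$ of positive measure. So $\prod\chi_i$ is $\cF_{k-1}$-measurable, and for $q\in B'$ the spectrum of the right side in $\widehat\bA_{k-1}$ contains $0$. For matrices $T\in\cO^{3\times3}$, define
$$
\Lambda(T)=\sum_i\sigma_i(Tb_i),
$$
using the maps from Lemma \ref{lem:symbol}. Then there is a countable subgroup $\Gamma$ such that $\Lambda$ is additive modulo $\Gamma$ and $\Lambda(T_q)\in\Gamma$ for $q\in B'$.

By \eqref{eq:ac}, the group $\Lambda^{-1}(\Gamma)$ contains a bounded internal set of positive Loeb measure. The measure on $\cO^{3\times3}$ is $\sigma$-finite, so this set cannot have uncountably many disjoint translates. Thus $\Lambda^{-1}(\Gamma)$ has countable index, and $\Lambda$ has countable image. Taking $T=tv^{\mathsf T}$, we see that $t\mapsto\sum\sigma_i(\langle b_i,v\rangle t)$ has countable image. This is the assertion.
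\end{proof}

Now fix the points $a_1,\dots,a_N$ of a frame and write $y_n=\omega(a_n)$. Let $\cG_k$ be the $\sigma$-algebra on ${}^*\Omega$ generated by $\st$ and all the $y_n^{-1}(\cB_k)$. Consider functions
\begin{equation}\label{eq:monomial}
G=\psi(\st\omega)\prod_nh_n(y_n)
\end{equation}
with bounded factors. If $h_n\in V_{\sigma_n}$ with $\sigma_n\in M_k$, we call $G$ a {\bf monomial} of {\bf frequency} $\eta=\sum\sigma_n\otimes a_n\in M_k^3$. Frequencies add when monomials are multiplied. Let $H_\eta$ be the closed span of the monomials of frequency $\eta$.

\begin{lemma}\label{lem:fibre}
Let $\ell$ be an internal line that contains a finite point.
\begin{enumerate}
\item[(a)] For $k\geq1$, $L^2(\cG_k)$ is the orthogonal sum of the spaces $H_\eta$, $\eta\in M_k^3$.
\item[(b)] If $v\in\R^3$, $\ell\subset v^\perp$ and $\langle\eta,v\rangle\ne0$, then $P_\ell H_\eta=0$. Also, $\int G\,dq=0$ for $G\in H_\eta$ and $\eta\ne0$.
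\item[(c)] There is $s=s(N)\geq 1$ such that a function \eqref{eq:monomial} satisfies $P_\ell G=0$ whenever, for some $m$, we have $a_m\notin\st\ell$ and $\E(h_m|\cB_s)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The monomials span $L^2(\cG_k)$, and orthogonality follows from Lemma \ref{lem:average}(b). For the other parts, note that $\|P_\ell G\|_2^2$ is the average over $\theta$ of
$$
I_\theta=\int G(\omega\circ R_\theta)\overline{G(\omega)}\,d\omega .
$$
This is an integral as in Lemma \ref{lem:average}, with the points $R_\theta a_n$ and $a_n$. In case (c), for almost every $\theta$, none of the points $\st R_\theta a_n$ equals $a_m$, and so $I_\theta=0$.

In case (b), let $G$ be a monomial and let $p\in\ell$ be finite. Then $R_\theta a-a=(T_z-\mathrm{Id})(a-p)$. For almost every $\theta$, the transpose of $T_z-\mathrm{Id}$ has a finite inverse on the plane perpendicular to $\ell$. So it maps some $v'\in\cO^3$ to $v$, and
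$$
\sum_n\langle R_\theta a_n-a_n,v'\rangle\sigma_n=\sum_n\langle a_n-p,v\rangle\sigma_n=\langle\eta,v\rangle\ne0 .
$$
Again $I_\theta=0$. Finally, $\int G\,dq=\int P_\ell G\,dq$ if $0\in\ell$. Given $\eta\ne0$, apply this to a line through $0$ in $v^\perp$, where $\langle\eta,v\rangle\ne0$.
\end{proof}

\section{Two estimates}\label{sec:estimates}

The first lemma performs one reweighting. It nearly prescribes many marginals at once, at a cost that vanishes when only one of them is non-trivial.

Let $\cP$ be a $\sigma$-algebra in a probability space. In this lemma, $\E$ is the conditional expectation on $\cP$, and $\|F\|^2=\E|F|^2$. Suppose we have $\sigma$-algebras $\cP\subset\cA_u\subset\cA_{uu'}$, with conditional expectations $\E_e$, satisfying the following.
\begin{enumerate}
\item[(I1)] If $e$ and $e'$ are disjoint and $|e|+|e'|\le3$, then $\cA_e$ and $\cA_{e'}$ are independent given $\cP$.
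\item[(I2)] The projections $\Pi_u=\E_u-\E$ and $\Pi_{uu'}=\E_{uu'}-\E_u-\E_{u'}+\E$ satisfy $\sum_e\|\Pi_eF\|^2\le2\|F\|^2$.
\end{enumerate}

\begin{lemma}\label{lem:step}
For $u\in U$, let $g_u$ be bounded and $\cA_u$-measurable, with values in $\{0\}\cup[\frac1{16},\infty)$ and $\E g_u=1$. Put
$$
\alpha_u=\|g_u-1\|^2,\qquad\kappa_u=\alpha_u(1+\alpha_u)^2,\qquad K=\sum_{uu'}\kappa_u\kappa_{u'} ,
$$
where the sum is over pairs of distinct elements. On the set $\{K\le\frac1{64}\}$ there are bounded functions $\varphi,\zeta_e\ge0$, measurable with respect to $\bigvee_e\cA_e$, such that $\E\varphi=1$ and
\begin{gather}
\E_{uu'}(\varphi\,\zeta_u\zeta_{u'}\zeta_{uu'})\le g_ug_{u'},\label{eq:step1}\\
\sum_e\Big(\big|\E[\varphi(1-\zeta_e)]\big|+\E[\varphi(1-\zeta_e)^2]\Big)\lesssim K.\label{eq:step2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\alpha=\sum\alpha_u$ and $\rho^2=\sum_{uu'}\alpha_u\alpha_{u'}\le K$. We first check that
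\begin{equation}\label{eq:rho}
(1+\alpha)^2\rho^2\lesssim K .
\end{equation}
Let $\alpha_u$ be the largest term and $\alpha'=\alpha-\alpha_u$. Then $\alpha\alpha'/2\le\rho^2\le\alpha\alpha'$, so $\alpha'\le1$. If $\alpha_u\le1$, \eqref{eq:rho} is clear. Otherwise $\alpha\le2\alpha_u$, and the left side is $\lesssim\kappa_u\alpha'\le K$.

\medskip

\emph{The density.} Put $d_u=g_u-1$, $S=\sum d_u$ and
$$
\varphi_0=(1+S)_+\prod_u\one_{\{g_u>0\}}=1+S+r_0 .
$$
We claim that, pointwise,
\begin{equation}\label{eq:pointwise}
r_0^2\le\Big(S^2-\sum_ud_u^2\Big)^2+2\sum_ud_u^2(S-d_u)^2 .
\end{equation}
If $r_0\ne0$, then $|r_0|=|1+S|$, and either some $d_u=-1$ or $S<-1$. In the first case $d_u^2(S-d_u)^2=r_0^2$. In the second case $|S-d_u|\ge|r_0|$ for all $u$, which suffices if $\sum d_u^2\ge1/2$. If instead $\sum d_u^2<1/2$, then $S^2-\sum d_u^2\ge|S|-1=|r_0|$. This proves \eqref{eq:pointwise}.

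Now $S^2-\sum d_u^2=2\sum_{uu'}d_ud_{u'}$, and $d_ud_{u'}$ is in the range of $\Pi_{uu'}$. By the dual form of (I2), the first term in \eqref{eq:pointwise} has expectation at most $8\rho^2$. By (I1), the second has expectation $4\rho^2$. So $\|r_0\|\le4\rho\le1/2$. Define
$$
\varphi=\varphi_0/\E\varphi_0=1+S+r .
$$
Then $\E r=0$ and $\|r\|^2\lesssim(1+\alpha)\rho^2$.

\medskip

\emph{Its marginals.} Let $p_e=\E_e\varphi$ and $\beta_u=\|p_u-1\|^2$. By (I1),
$$
p_u-g_u=\Pi_ur,\qquad\delta_{uu'}:=p_{uu'}-p_up_{u'}=\Pi_{uu'}r-(p_u-1)(p_{u'}-1).
$$
In particular $\beta_u\le2\alpha_u+2\|\Pi_ur\|^2$. From (I1), (I2) and \eqref{eq:rho},
\begin{equation}\label{eq:errors}
\sum_u\|p_u-g_u\|^2+\sum_{uu'}\big(\beta_u\beta_{u'}+\|\delta_{uu'}\|^2\big)\lesssim\rho^2+(1+\alpha)\|r\|^2+\|r\|^4\lesssim K .
\end{equation}

\emph{The weights.} Let $Y_u=\{p_u\ge\frac1{32}\}$ and $\zeta_u=\one_{Y_u}g_u/p_u$. Let $\zeta_{uu'}=\min(2,p_up_{u'}/p_{uu'})$ on $Y_u\cap Y_{u'}$, and $\zeta_{uu'}=1$ elsewhere. Then \eqref{eq:step1} holds.

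Outside $Y_u$, either $g_u=p_u=0$, or $g_u\ge\frac1{16}$ and $p_u\le g_u/2$. In both cases $p_u\le g_u\lesssim(p_u-g_u)^2$. Hence the two quantities
$$
\E[\varphi(1-\zeta_u)]=\E[g_u\one_{Y_u^c}],\qquad
\E[\varphi(1-\zeta_u)^2]=\E\Big[\frac{(p_u-g_u)^2}{p_u}\one_{Y_u}+p_u\one_{Y_u^c}\Big]
$$
are $\lesssim\|p_u-g_u\|^2$.

For a pair, drop the subscript $uu'$. On $Y_u\cap Y_{u'}$ we have
$$
|p(1-\zeta)-\delta|+p(1-\zeta)^2\lesssim\delta^2 .
$$
Indeed, if $p\ge p_up_{u'}/2$, then $p(1-\zeta)=\delta$ and $p\gtrsim1$. Otherwise $\zeta=2$ and $p\le|\delta|\lesssim\delta^2$. Moreover $\E_u\delta=\E_{u'}\delta=0$, so by Cauchy--Schwarz, (I1) and Chebyshev's inequality,
$$
\big|\E[\delta\one_{Y_u}\one_{Y_{u'}}]\big|=\big|\E[\delta\one_{Y_u^c}\one_{Y_{u'}^c}]\big|\lesssim\|\delta\|^2+\beta_u\beta_{u'} .
$$
Now \eqref{eq:step2} follows from \eqref{eq:errors}.
\end{proof}

The second lemma will show that two points are rarely affected at the same time.

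\begin{lemma}\label{lem:riesz}
Let $a_1,\dots,a_N$ be non-zero, with $|a_{n+1}|\le|a_n|/2$. Let $p_j\ge0$, $j\in\Z$, be Borel functions on $\T^3$ with $p=\sum_jp_j\le1$. Then
$$
\sum_{m<n}\sum_j\int_\Omega p_{j-3^m}(\omega(a_m))\,p_{j-3^n}(\omega(a_n))\,d\omega\lesssim\int p .
$$
\end{lemma}

\begin{proof}
We may assume that only finitely many $p_j$ are non-zero. Let $\gamma_m$ be the periodized Gaussian of variance $|a_m|^2$. For $m<n$, the vector $T_q(a_m-a_n)$ has length at most $6|a_m|$ and density $\lesssim|a_m|^{-3}$. So the $(m,n)$ term of the sum is at most a constant times
$$
c_{mn}=\sum_j\int p_{j-3^m}\cdot(\gamma_m*p_{j-3^n}).
$$
For a trigonometric polynomial $R$ on $\T$, put
$$
B_m(R)=\sum_{j,j'}\widehat R(j-j')\int p_j\cdot(\gamma_m*p_{j'})
=\sum_{\xi\in\Z^3}\widehat{\gamma_m}(\xi)\int_\T R(t)\Big|\sum_j\widehat{p_j}(\xi)e(-jt)\Big|^2dt .
$$
If $R\ge0$, the second expression shows that $0\le B_m(R)\le B_{m+1}(R)$. Given $I\subset\{1,\dots,N\}$, consider the Riesz products
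$$
R_m(t)=\prod_{n\in I\cup\{1,\dots,m\}}(1+\cos2\pi3^nt).
$$
Their coefficients lie in $[0,1]$. The coefficients of $R_m-R_{m-1}$ are non-negative, and the one at $3^n-3^m$ is $1/4$ if $m\notin I$ and $n\in I$. Therefore
$$
\frac14\sum_{\substack{m<n\\m\notin I,\ n\in I}}c_{mn}\le\sum_{m=1}^NB_m(R_m-R_{m-1})\le B_N(R_N)\le\int p\cdot(\gamma_N*p)\le\int p .
$$
Averaging over all $I$ gives $\sum_{m<n}c_{mn}\le16\int p$.
\end{proof}

\section{Semicontinuity of the loss}\label{sec:semi}

\noindent{\bf Proof of Proposition \ref{prop:semi}.} Take any system $(\Phi,Z)$ for $f$ on $\cC$. We may assume that $\Phi=0$ for $x\notin X_f$. Call $\int\Phi(1-J)$ its \emph{value}. We will adapt the system to the functions $f_i$, losing at most $C_0D$ in value, up to an arbitrarily small error.

Fix $\epsilon\in(0,1)$. Let $F:\bA\to[\epsilon,1]$ be the ultralimit of $\epsilon+(1-\epsilon)f_i$, and put $F_k=\E(F|\cB_k)$. By weak convergence,
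$$
F_0\ge f\circ\st,\qquad\|F-F_0\|_2^2\le D .
$$
The lines of the frames $\cC_i$ define a finite family $\cL^*$ of internal lines. Each $\ell\in\cL^*$ satisfies (F2), and contains the same points $a_n$ as $\st\ell$.

Compose $\Phi$ and the $Z_e$ with $\st$. The resulting functions on ${}^*\Omega$ satisfy (S1), (S2) and
$$
P_\ell(\Phi Z_\ell)\le W_\ell(F_0)\qquad(\ell\in\cL^*).
$$
For the added lines this follows from \eqref{eq:eight}, the identity $P_\ell(\Phi\circ\st)=(P_{\st\ell}\Phi)\circ\st$ and the assumption on the constants. Let $s$ be as in Lemma \ref{lem:fibre}(c). We pass from $F_0$ to $F_s$ in many steps, and then to $F$.

\medskip

{\it Step 1: ordering the frequencies.} Let $1\le k\le s$. Choose a basis of $M_k$ over the field $\Q(\tau)$. Define the degree of $\sigma\in M_k$ as the largest degree of its coordinates, viewed as rational functions of $\tau$, with $\deg 0=-\infty$. The sets $M^j=\{\deg\sigma\le j\}$, $j\in\Z$, are increasing $\Q$-subspaces. Their union is $M_k$, their intersection is $\{0\}$, and $\tau M^j=M^{j+1}$.

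The closure in $L^2$ of a unital algebra of bounded functions, closed under conjugation, is $L^2$ of a $\sigma$-algebra. In this way the spaces $V_\sigma$ with $\sigma\in M^j$ define a $\sigma$-algebra $\cB_{k,j}$. Put
$$
F_{k,j}=\E(F|\cB_{k,j}),\qquad\nu_{k,j}=\E\big((F_{k,j}-F_{k,j-1})^2\,\big|\,\cB_{k,j-1}\big).
$$
In $L^2$, $F_{k,j}$ tends to $F_{k-1}$ as $j\to-\infty$, and to $F_k$ as $j\to\infty$. By orthogonality of martingale differences,
\begin{equation}\label{eq:energy}
\sum_{k,j}\E(\nu_{k,j}|\cB_0)\le1,\qquad\sum_{k,j}\int\nu_{k,j}\le D .
\end{equation}

Let $\mu(z)=0$ for $0\le z\le3/4$, and $\mu(z)=\max(\frac14,4z-3)$ for $z>3/4$. Then
$$
4z-3\le\mu(z)\le\min(z^4,4z),\qquad|\mu(z)-1|\le4|z-1| .
$$
With $z=F_{k,j}/F_{k,j-1}$, define
$$
g_{k,j}=\frac{\mu(z)}{\E(\mu(z)|\cB_{k,j-1})} .
$$
The denominator lies in $[1,4]$. So $g_{k,j}\le z^4$, and $g_{k,j}$ takes values in $\{0\}\cup[\frac1{16},\infty)$. Its conditional variance $\alpha_{k,j}$ given $\cB_{k,j-1}$ is at most $16\nu_{k,j}/F_{k,j-1}^2$. Since $\nu_{k,j}\le F_{k,j-1}\le1$, we obtain
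\begin{equation}\label{eq:kappa}
F_{k,j-1}^4\,\alpha_{k,j}(1+\alpha_{k,j})^2\lesssim\nu_{k,j} .
\end{equation}

\medskip

{\it Step 2: reweighting.} Fix a large integer $L$. We modify $(\Phi,Z)$ once for each $(k,j)$ with $1\le k\le s$ and $-L<j\le L$, in lexicographic order. Let $\Gamma_n$ be the product of the functions $g_{k,j-3^n}$ over the times $(k,j)$ completed so far. We will maintain (S1), (S2) and
\begin{equation}\label{eq:invariant}
P_\ell(\Phi Z_\ell)\le W_\ell(F_0)\prod_{a_n\in\ell}\Gamma_n(y_n)\qquad(\ell\in\cL^*).
\end{equation}

For a subgroup $S\subset M_k^3$, let $\cG(S)$ be the $\sigma$-algebra whose $L^2$ space is $\bigoplus_{\eta\in S}H_\eta$. Put $S_j=(M^j)^3$. After time $(k,j)$ our functions will be $\cG(S_j)$-measurable. Before it they are then measurable with respect to
$$
\cP=\cG(S_{j-1}).
$$
This is also true at the first time of order $k$, because $L^2(\cG_{k-1})\subset H_0$. Define
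$$
\cA_e=\cG(S_{j,e}),\qquad S_{j,e}=S_{j-1}+\sum_{u\in e}M^j\otimes u .
$$

We verify (I1) and (I2). With $Y=M^j/M^{j-1}$, we have $S_j/S_{j-1}=Y\otimes_\Q\Q^3$, and $S_{j,e}$ corresponds to $Y\otimes\Span_\Q e$. If $e,e'$ are as in (I1), their spans meet only in $0$. So a product of monomials with frequencies in $S_{j,e}$ and $S_{j,e'}$ has frequency in $S_{j-1}$ only if both factors do. This gives (I1).

Next, sums of the $H_\eta$ over different cosets of $S_{j-1}$ are orthogonal conditionally on $\cP$. The operator $\Pi_u$ selects the non-zero elements of $Y\otimes u$. The operator $\Pi_{uu'}$ selects the elements of $Y\otimes\Span_\Q(u,u')$ outside $Y\otimes u$ and $Y\otimes u'$. By general position, no element is selected more than twice. This gives (I2).

If $h\in V_\sigma$, then $h(y_n)$ has frequency $\sigma\otimes a_n$. By (F1), this frequency lies in $S_j$ exactly when $\deg\sigma\le j-3^n$, and then it lies in $S_{j,u_n}$. In particular,
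$$
\E(h(y_n)|\cP)=\E(h|\cB_{k,j-1-3^n})(y_n)\qquad(h\in L^2(\cB_k)).
$$
We may therefore apply Lemma \ref{lem:step} with $g_{u_n}=g_{k,j-3^n}(y_n)$, and with $g_u=1$ for the other $u\in U$. Here $\alpha_{u_n}=\alpha_{k,j-3^n}(y_n)$. Put $\varphi=\zeta_e=1$ where $K>1/64$, and define
$$
Z_e'=\min(1,Z_e\zeta_e),\qquad\Phi'=\Phi\,\varphi\,\one_{\{K\le1/64\}}\one_{\{J'\le1\}},
$$
where $J'$ is formed from the $Z'_e$.

Clearly (S1) holds. The function $\Phi(\varphi-1)$ is orthogonal to $H_0$, so its integral in $q$ vanishes by Lemma \ref{lem:fibre}(b). This gives (S2). For \eqref{eq:invariant}, let $e_\ell=uu'$, and let $v\ne0$ be a rational vector perpendicular to $u$ and $u'$. Then
$$
\Phi'Z'_\ell\le G:=\Phi Z_\ell\one_{\{K\le1/64\}}\,\varphi\,\zeta_u\zeta_{u'}\zeta_{uu'} .
$$
The function $G$ is $\cG(S_j)$-measurable, and $\langle\eta,v\rangle\ne0$ for all $\eta\in S_j\setminus S_{j,uu'}$. By Lemma \ref{lem:fibre}(b) and \eqref{eq:step1},
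$$
P_\ell G=P_\ell\E_{uu'}G\le P_\ell(\Phi Z_\ell\,g_ug_{u'})=g_ug_{u'}P_\ell(\Phi Z_\ell).
$$
The last equality holds because $g_u$ and $g_{u'}$ are invariant under rotation about $\ell$, by (F2). So \eqref{eq:invariant} is maintained.

\medskip

{\it Step 3: the cost.} We have
$$
(1-Z_e')^2\le(1-Z_e\zeta_e)^2=(1-Z_e)^2+2Z_e(1-Z_e)(1-\zeta_e)+Z_e^2(1-\zeta_e)^2 .
$$
By \eqref{eq:step2}, $\E(\varphi J'|\cP)\le J+O(K)$. Discarding $\{J'>1\}$ does not decrease the value, and discarding $\{K>1/64\}$ costs at most $64\int\Phi K$. So the value decreases by $O(\int\Phi K)$ at time $(k,j)$, with an absolute constant.

To sum these costs, put
$$
\Theta=\prod_{n=1}^N\prod_{k=1}^s\max\Big(1,\frac{F_{k-1}}{F_{k,-L-3^n}}\Big)\max\Big(1,\frac{F_{k,L-3^n}}{F_k}\Big).
$$
Since $F\ge\epsilon$, this function is bounded uniformly in $L$, and it tends to $1$ in measure as $L\to\infty$. The bounds $g_{k,j}\le(F_{k,j}/F_{k,j-1})^4$ telescope. They give
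\begin{equation}\label{eq:telescope}
F_0^4\Gamma_n\le(\Theta F_{k,j-1-3^n})^4\ \text{ before time }(k,j),\qquad F_0^4\Gamma_n\le(\Theta F_s)^4\ \text{ at the end.}
\end{equation}

The term $\kappa_{u_m}\kappa_{u_n}$ of $K$ depends only on $y_m$ and $y_n$. It is therefore invariant under rotation about the line through $a_m$ and $a_n$, which belongs to $\cL^*$ by (F3). By \eqref{eq:eight}, \eqref{eq:invariant}, \eqref{eq:telescope} and \eqref{eq:kappa},
$$
\int\Phi K\lesssim\sum_{m<n}\int(\Theta^4\nu_{k,j-3^m})(y_m)\,(\Theta^4\nu_{k,j-3^n})(y_n).
$$
Sum over all times. Since $\nu_{k,j}\le1$ and $\sum\nu_{k,j}$ is integrable, dominated convergence lets us replace $\Theta$ by $1$, with an error $o(1)$ as $L\to\infty$.

The pair $(y_m,y_n)$ has a density that is a function of $\st(y_m-y_n)$. So we may also replace each $\nu_{k,j}$ by $\E(\nu_{k,j}|\cB_0)$, which is a Borel function on $\T^3$ composed with $\st$. Now apply Lemma \ref{lem:riesz} for each $k$, and use \eqref{eq:energy}. The total decrease in value is at most
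$$
C_0D+o(1)\qquad(L\to\infty),
$$
with $C_0$ absolute.

\medskip

{\it Step 4: the uniform part.} Our functions are now $\cG_s$-measurable. Let
$$
g=\frac{F^4}{\E(F^4|\cB_s)}\le\Big(\frac F{F_s}\Big)^4,
$$
and multiply $\Phi$ by $\prod_ng(y_n)$. We have $\E(h(g-1)|\cB_s)=0$ for all $h\in L^\infty(\cB_s)$. Removing one factor at a time by Lemma \ref{lem:fibre}(c), we get
\begin{equation}\label{eq:uniform}
P_\ell\Big(G\prod_{a_n\notin\st\ell}g(y_n)\Big)=P_\ell G
\end{equation}
for monomials $G$ of order $s$, and hence for all $G\in L^2(\cG_s)$. For a line through $0$ that avoids all the $a_n$, this shows that (S2) and the value are preserved. For $\ell\in\cL^*$, we combine \eqref{eq:uniform} with \eqref{eq:invariant} and \eqref{eq:telescope}. The new density satisfies
\begin{equation}\label{eq:final}
P_\ell(\Phi Z_\ell)\le W_\ell(\Theta F).
\end{equation}

\medskip

{\it Step 5: returning to $f_i$.} Write $\Phi$ and $Z_e$ as ultralimits of Borel functions $\Phi_i$ and $Z_{e,i}$ with the same bounds. Set $\Phi_i=0$ where $J_i>1$ or $x\notin X_f$. This does not decrease the ultralimit of the values. Then multiply $\Phi_i$ by
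$$
\min\Big(1,\frac1{\int\Phi_i\,dq}\Big)\prod_\ell\min\Big(1,\frac{W_\ell(f_i)}{P_\ell(\Phi_iZ_{\ell,i})}\Big),
$$
where $\ell$ runs over the lines of $\cC_i$, and a factor with zero denominator is $1$. The result is a system for $f_i$ on $\cC_i$. By \eqref{eq:eight}, the mass removed is at most
$$
\Big\|\Big(\int\Phi_i\,dq-1\Big)_+\Big\|_1+8\sum_\ell\big\|\big(P_\ell(\Phi_iZ_{\ell,i})-W_\ell(f_i)\big)_+\big\|_1 .
$$
By (S2) and \eqref{eq:final}, the ultralimit of this is $O(\epsilon\,\#\cL^*)+o(1)$ as $L\to\infty$.

Finally, $X_{f_i}\setminus X_f$ contributes at most its measure to the loss, and this tends to zero by \eqref{eq:weak}. If $\mathrm{Val}$ is the value of the system we started with, we have shown that
$$
\liminf_{i\to\infty}\Loss_{\cC_i}(f_i)\le|X_f|-\mathrm{Val}+C_0D+O(\epsilon\,\#\cL^*)+o(1).
$$
Let $L\to\infty$ and then $\epsilon\to0$. The infimum of $|X_f|-\mathrm{Val}$ over all systems is $\Loss_\cC(f)$, and the proof is complete. \qquad$\Box$

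\end{document}
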